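\documentclass[11pt,letterpaper]{article}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\cdom}{c_{\mathrm{dom}}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\gape}{\mathrm{gap}_{\mathrm{edge}}}
\newcommand{\gapp}{\mathrm{gap}_{\mathrm{poly}}}

\title{Embedding $\ell_1$ metrics into random lines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\vspace*{-0.5in}

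\begin{abstract}
We show that for every $n$-point set $X \subseteq \ell_1$ there is a random
function $f : X \to \R$ that is always $1$-Lipschitz and satisfies
$\E|f(x)-f(y)| \geq \|x-y\|_1/D$ for all $x,y \in X$, where
$D = O(\sqrt{\log n \log\log n})$. In the language of Matou\v{s}ek and
Rabinovich, $X$ has a dominated $\ell_1$ embedding with distortion $D$. The best
previous bound was $O(\log n)$, which holds for every metric space. The Hamming
cube requires $\sqrt{\log n}$, so the worst-case distortion is
$(\log n)^{1/2+o(1)}$.

It follows that $X$ embeds with distortion $O(D)$ into $\ell_\infty$ of dimension
$O(\log n)$, by a map that works for all symmetric norms at once. It also follows
that in any graph with $n$ terminals, the flow-cut gap for vertex or polymatroid
capacities is at most $O(D)$ times the gap for edge capacities.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

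\section{Introduction}

Many constructions in metric geometry and graph partitioning study a finite metric
space $(X,d)$ through its real-valued Lipschitz functions. How much these
functions reveal is measured by the \emph{dominated distortion} $\cdom(X)$. This
is the least $D$ for which there is a random function $f : X \to \R$ such that,
for all $x,y \in X$,
\begin{equation}\label{eq:dom}
  |f(x)-f(y)| \leq d(x,y) \ \text{ always,}
  \qquad\text{and}\qquad
  \E\,|f(x)-f(y)| \geq \frac{d(x,y)}{D}\,.
\end{equation}
The notion was introduced by Matou\v{s}ek and Rabinovich \cite{MR01}. Requiring
the upper bound in \eqref{eq:dom} only in expectation gives the usual $\ell_1$
distortion $c_1(X)$. The pointwise requirement matters when many pairs have to be
controlled together, such as all the edges at a vertex. For this reason dominated
embeddings are used to round flow relaxations with vertex and polymatroid
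capacities, where ordinary $\ell_1$ embeddings do not suffice \cite{FHL08,CKRV12}.

Bourgain's embedding \cite{Bou85} shows that $\cdom(X) \leq O(\log n)$ for every
$n$-point metric space, and this is tight for expanders \cite{LLR95}. The bound
improves to $O(\sqrt{\log n})$ for subsets of $\ell_2$ \cite{MR01} and for
series-parallel metrics \cite{BKL07}. (For Euclidean sets, the sharp bound for the
related notion of average distortion was found recently \cite{Spa26}.)

For subsets of $\ell_1$, the Hamming cube gives a lower bound of $\sqrt{\log n}$
\cite{MR01}, and two weakenings of \eqref{eq:dom} are known to hold with
$D \leq O(\sqrt{\log n})$. The structure theorem of Arora, Rao, and Vazirani
\cite{ARV09} gives a $1$-Lipschitz function that satisfies the lower bound on
average over the pairs. Chang, Naor, and Ren \cite{CNR24}, sharpening
\cite{ALN08}, proved that the Euclidean distortion $c_2(X)$ is $O(\sqrt{\log n})$.
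This gives the lower bound for every pair, but the upper bound only in mean
square. Passing from a Euclidean embedding to a dominated one costs another factor
of $\sqrt{\log n}$, and that loss is essentially unavoidable in general
\cite{MR01}. To our knowledge, no bound of the form $\cdom(X) \leq o(\log n)$ was
known for $n$-point subsets of $\ell_1$.

We prove that $\cdom(X) \leq O(\sqrt{\log n\log\log n})$ for all such sets, so the
correct power of $\log n$ is $1/2$. The difficulty is that one function must serve
all distance scales, and the slopes contributed by different scales can add up. We
prevent this by separating points in a seminorm that changes with the location and
the scale. The seminorm leaves out every coordinate along which the coarser scales
have already built up a large slope.

\subsection{Results for dominated embeddings}

Throughout, $\log$ is the logarithm to base $2$, and $a \ls b$ means that
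$a \leq Cb$ for a universal constant $C$. The following theorem is proved in
Section~\ref{sec:multi}.

\begin{theorem}\label{thm:main}
There are universal constants $C,c > 0$ such that for every $n \geq 4$ and every
$n$-point set $X \subseteq \ell_1$, there is a random $1$-Lipschitz function
$f : X \to \R$ satisfying
\[
  \Pr\left( |f(x)-f(y)| \geq \frac{\|x-y\|_1}{C\sqrt{\log n \log\log n}} \right)
  \geq c\,, \qquad \forall x,y \in X\,.
\]
\end{theorem}

Composing $f$ with an optimal embedding into $\ell_1$ compares the three notions
of distortion for an arbitrary metric space. The first two inequalities below are
standard.

\begin{corollary}\label{cor:compare}
Every metric space $X$ with $n \geq 4$ points satisfies
\[
  c_1(X) \leq c_2(X) \leq \cdom(X) \ls c_1(X) \sqrt{\log n\log\log n}\,.
\]
\end{corollary}

The main theorem of \cite{MR01} is the bound $\cdom(X) \ls c_2(X)\sqrt{\log n}$.
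Corollary~\ref{cor:compare} replaces $c_2(X)$ by $c_1(X)$, which can be smaller by
a factor of $\sqrt{\log n}$, and pays a factor of $\sqrt{\log\log n}$.

\subsection{Logarithmic dimension and flow-cut gaps}

Every $n$-point metric space embeds into $\ell_p$ with distortion and dimension
both $O(\log n)$ \cite{ABN11}. For subsets of $\ell_1$ and $p \leq 2$, a random
projection of the embedding of \cite{CNR24} lowers the distortion to
$O(\sqrt{\log n})$. For $p > 2$ the same argument gives $O((\log n)^{1-1/p})$, and
at $p=\infty$ it gives no improvement. Theorem~\ref{thm:main} handles every $p$
with a single map. Call a norm on $\R^k$ \emph{symmetric} if it is invariant under
permutations and sign changes of the coordinates.

\begin{theorem}[Logarithmic dimension]\label{thm:dim}
For every set $X \subseteq \ell_1$ with $n \geq 4$ points, there are
$k \ls \log n$ and $\Phi : X \to \R^k$ such that for every symmetric norm
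$\|\cdot\|$ on $\R^k$ with $\|(1,\ldots,1)\| = 1$,
\[
  \frac{\|x-y\|_1}{\sqrt{\log n\log\log n}} \ls \|\Phi(x)-\Phi(y)\| \leq \|x-y\|_1\,,
  \qquad \forall x,y \in X\,.
\]
\end{theorem}

Next, consider a connected graph $G$ and a set $S$ of terminals. Let $\gape(G,S)$
be the supremum of the ratio between the sparsest cut and the maximum concurrent
flow, over all edge capacities and all demands between terminals. Let $\gapp(G,S)$
be the same quantity for the undirected polymatroid networks of \cite{CKRV12}. In
these networks, a monotone submodular function at each vertex bounds the total
flow on every set of incident edges. Up to constant factors, they include
vertex-capacitated networks (see \cite[\S 1.1]{LMM12}).

\begin{theorem}[Comparison of flow-cut gaps]\label{thm:flow}
If $|S| = n \geq 4$, then
\[
  \gapp(G,S) \ls \gape(G,S) \sqrt{\log n\log\log n}\,.
\]
\end{theorem}

Thus a family of graphs with bounded gap for edge capacities has gap
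$O(\sqrt{\log n\log\log n})$ for vertex capacities, whereas the general bound is
$O(\log n)$ \cite{FHL08}. For series-parallel graphs, an $O(\sqrt{\log n})$ bound
was proved in \cite{BKL07}. Both theorems are derived in Section~\ref{sec:app}.

\subsection{Discussion of the bounds}\label{sec:discussion}

We recall the standard lower bounds.

\begin{lemma}\label{lem:cube}
Let $X = \{0,1\}^m \subseteq \ell_1$. Then $\cdom(X) \geq \sqrt{m}$, and every
embedding of $X$ into $\ell_\infty^k$ has distortion at least
$\sqrt{m/(2\ln (2k))}$.
\end{lemma}

\begin{proof}
Let $f : X \to \R$ be $1$-Lipschitz, let $x \in X$ be uniform, and let $\bar x$ be
its antipode, which is at distance $m$ from $x$. The Efron--Stein inequality gives
$\mathrm{Var}(f) \leq m/4$. Hence $\E|f(x)-f(\bar x)| \leq \sqrt m$, which proves
the first claim. The bounded differences inequality gives
$\Pr(|f(x)-f(\bar x)| \geq m/D) \leq 2e^{-m/(2D^2)}$. A union bound over the
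coordinates of a $1$-Lipschitz embedding with distortion $D$ now shows that
$2ke^{-m/(2D^2)} \geq 1$.
\end{proof}

So Theorem~\ref{thm:main} is optimal up to a factor of $O(\sqrt{\log\log n})$, and
for $\ell_\infty$ the distortion in Theorem~\ref{thm:dim} is optimal up to a
factor of $O(\log\log n)$. We do not know whether the factor $\sqrt{\log\log n}$
in Theorem~\ref{thm:main} can be removed. It enters the proof only through
\eqref{eq:overshoot}. Also, the results of \cite{ARV09,CNR24} hold for all metrics
of negative type, whereas our argument uses the coordinates of $\ell_1$ and does
not cover that larger class.

\subsection{Freezing coordinates across scales}\label{sec:overview}

\paragraph{Random signs.}
For each dyadic scale $\tau$, the work \cite{CNR24} supplies a random function
$u_\tau$ that is likely to differ by $\tau$ on any given pair at distance about
$\tau$. Its slope near a point $z$ is $O(\sqrt{\gamma_\tau(z)})$, where
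$\gamma_\tau(z)$ is the logarithm of a ratio between the numbers of points in two
balls around $z$ with radii comparable to $\tau$. As in \cite{FRT04,KLMN05}, these
numbers telescope, so $\sum_\tau \gamma_\tau(z) \ls \log n$. With independent
signs $\eps_\tau$, the sum $\sum_\tau \eps_\tau u_\tau$ therefore has slope
$O(\sqrt{\log n})$ on any fixed pair, in mean square. But there are many pairs,
and on one of them the contributions of $\log n$ scales may all have the same
sign.

\paragraph{Freezing.}
We place $X$ at the corners of a weighted cube and build a smooth function $F$ on
the solid cube, from coarse scales to fine ones. The Lipschitz constant of $F$ is
its largest partial derivative, and each partial derivative evolves as a
martingale with total variance $O(\log n)$. When the $i$th derivative exceeds a
large multiple of $\sqrt{\log n}$ in some region, we \emph{freeze} coordinate $i$
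there: the next separators in that region are built from the other coordinates
only. They exist because deleting coordinates leaves an $\ell_1$ pseudometric.
Each coordinate is frozen with small probability, so any given pair is likely to
keep half of its distance until its own scale is reached.

Freezing coordinates that hit a barrier is familiar from discrepancy theory
\cite{BF81,LM15}. The closest precedent in metric embeddings is \cite{BKL07},
where Lipschitz functions on series-parallel graphs are obtained by letting the
slopes of the edges perform a random walk.

\paragraph{Stages.}
The frozen set can be chosen consistently on a region only if the gradient of the
current function is nearly constant there. Our separator at scale $\tau$ has a
nearly constant gradient only over distances $\tau/(\log n)^{O(1)}$. We therefore
process $O(\log\log n)$ consecutive scales in each stage, and leave a gap of
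comparable length before the next stage. A random shift puts each pair in some
stage with constant probability. The frozen set is not updated within a stage, so
a derivative can pass its barrier, but by Cauchy--Schwarz it does so by at most
$O(\sqrt{\log n\log\log n})$.

\subsection{Preliminaries}

From now on, $X \subseteq \ell_1$ is a fixed set of $n \geq 4$ points.

\subsubsection{Calculus on the weighted cube}

Splitting each coordinate into its level sets writes the metric on $X$ as a
positive combination of finitely many cut metrics. We may therefore assume that
$X \subseteq \{0,1\}^N$, and that its metric is $d := d_{[N]}$, where
$[N] := \{1,\ldots,N\}$,
\[
  d_I(z,z') := \sum_{i \in I} \mu_i |z_i - z'_i| \qquad \text{for } I \subseteq [N]\,,
\]
and $\mu_1,\ldots,\mu_N > 0$ are fixed weights. Let $Q := [0,1]^N$. For an
infinitely differentiable function $F : \R^N \to \R$, write
\[
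  \nabla_i F := \frac{1}{\mu_i}\frac{\partial F}{\partial z_i}\,, \qquad
  \|\nabla F(z)\|_\infty := \max_{i \in [N]} |\nabla_i F(z)|\,, \qquad
  H(F) := \max_{z \in Q} \max_{i,j \in [N]} |\nabla_i\nabla_j F(z)|\,.
\]
Integrating along a segment shows that for all $z,z' \in Q$,
\begin{align}
  |F(z)-F(z')| &\leq d(z,z') \max_{w \in Q}\|\nabla F(w)\|_\infty\,, \label{eq:first}\\
  \|\nabla F(z)-\nabla F(z')\|_\infty &\leq d(z,z')\, H(F)\,. \label{eq:second}
\end{align}

\subsubsection{Random partitions and random zero sets}

The proof of Theorem~\ref{thm:main} uses two known results. Here $B(x,r)$ denotes
a closed ball.

\begin{lemma}[Padded partitions; see \cite{Bar96,FRT04,KLMN05}]\label{lem:padded}
There is a universal constant $A$ such that for every $T > 0$, every $n$-point
metric space has a random partition into clusters of diameter at most $T$ with the
following property. For each point $x$, with probability at least $1/2$, the ball
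$B(x,T/(A\log n))$ is contained in one cluster.
\end{lemma}

\begin{theorem}[{\cite[Theorem 1]{CNR24}}]\label{thm:cnr}
There are universal constants $\beta,p_0 > 0$ and $\kappa > 1$ such that the
following holds. Let $(Y,\rho)$ be a finite metric space isometric to a subset of
$\ell_1$, let $\nu$ be a finite measure on $Y$ with full support, and let
$\tau > 0$. Then there is a random nonempty set $Z \subseteq Y$ such that for all
$x,y \in Y$ with $\rho(x,y) \geq \tau$,
\[
  \Pr\left( x \in Z \ \text{ and } \ \rho(y,Z) \geq
  \beta\tau \left(1+\ln \frac{\nu(B(y,\kappa\beta\tau))}{\nu(B(y,\beta\tau))}\right)^{-1/2}
  \right) \geq p_0\,.
\]
\end{theorem}

In \cite{CNR24} this is stated for spaces that embed quasisymmetrically into
Hilbert space, with $\beta$ depending only on the modulus of the embedding. The
square root of an $\ell_1$ metric is Euclidean, so here the modulus is
$t \mapsto \sqrt t$. We fix a power of two $K \geq \max(4,1/\beta,\kappa\beta)$,
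which is a universal constant.

\section{Smooth separators at a single scale}\label{sec:single}

For $P \subseteq X$, $I \subseteq [N]$, $z \in Q$, and $r,\tau > 0$, define
\[
  V_{P,I}(z,r) := \max\bigl(1, |\{x \in P : d_I(z,x) \leq r\}|\bigr)\,, \qquad
  \gamma_{P,I,\tau}(z) := \log \frac{V_{P,I}(z,2K\tau)}{V_{P,I}(z,\tau/(2K))}\,.
\]
Note that $0 \leq \gamma_{P,I,\tau}(z) \leq \log n$. This section turns the zero
sets of Theorem~\ref{thm:cnr} into smooth functions on the cube.

\begin{theorem}\label{thm:single}
Consider a nonempty set $P \subseteq X$, a set $I \subseteq [N]$, and $\tau > 0$,
and write $\gamma := \gamma_{P,I,\tau}$. There is a finitely supported
distribution on infinitely differentiable functions $u : \R^N \to [0,\infty)$ such
that every $u$ in the support satisfies
\begin{enumerate}[label=\textup{(S\arabic*)}]
  \item\label{S:coord} $\nabla_i u = 0$ for every $i \notin I$,
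  \item\label{S:slope} $u(z)/\tau + \|\nabla u(z)\|_\infty \ls
        \min\bigl(\gamma(z), \sqrt{\gamma(z)}\bigr)$ for every $z \in Q$,
  \item\label{S:smooth} $H(u) \ls (\log n)^2/\tau$,
\end{enumerate}
and moreover,
\begin{enumerate}[label=\textup{(S\arabic*)},start=4]
  \item\label{S:sep} $\Pr(|u(x)-u(y)| \geq \tau) \geq p_0$ for all $x,y \in P$
        with $\tau \leq d_I(x,y) < 2\tau$.
\end{enumerate}
\end{theorem}

\subsection{Cutoff functions}

The distance to a corner of the cube is an affine function on $Q$. Hence the usual
log-sum-exp smoothing of a minimum applies to the distance from a set of corners,
and the resulting bounds do not depend on $N$.

\begin{lemma}\label{lem:cutoff}
For $Y \subseteq X$, $I \subseteq [N]$, and $\Delta > 0$, there is an infinitely
differentiable function $\chi = \chi_{Y,I,\Delta} : \R^N \to [0,1]$, depending
only on the coordinates in $I$, such that for all $z \in Q$:
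\begin{enumerate}[label=\textup{(\alph*)}]
  \item If $d_I(z,Y) \leq \Delta/4$, then $\chi(z) = 1$.
  \item If $d_I(z,Y) \geq \Delta$, then $\chi$ and all its derivatives vanish at $z$.
  \item $\|\nabla\chi(z)\|_\infty \ls 1/\Delta$ and $H(\chi) \ls (\log n)/\Delta^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $Y$ is empty, then $d_I(z,Y) = \infty$ and we take $\chi = 0$. Otherwise, let
$\theta := 4(\ln n)/\Delta$ and define
\[
  \ell_y(z) := \sum_{i \in I} \mu_i\bigl(y_i + (1-2y_i)z_i\bigr)\,, \qquad
  \psi(z) := -\frac1\theta \ln \sum_{y \in Y} e^{-\theta \ell_y(z)}\,.
\]
For $z \in Q$ we have $\ell_y(z) = d_I(z,y)$. Since $|Y| \leq n$, this gives
\begin{equation}\label{eq:softmin}
  d_I(z,Y) - \Delta/4 \leq \psi(z) \leq d_I(z,Y)\,.
\end{equation}
Choose $y \in Y$ at random with probability proportional to
$e^{-\theta\ell_y(z)}$. Then for $i,j \in I$,
\[
  \nabla_i\psi(z) = \E\,[1-2y_i]\,, \qquad
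  \nabla_i\nabla_j\psi(z) = -\theta\, \mathrm{Cov}(1-2y_i,\,1-2y_j)\,,
\]
so $|\nabla_i \psi| \leq 1$ and $|\nabla_i\nabla_j\psi| \leq \theta$.

Fix an infinitely differentiable function $\sigma : \R \to [0,1]$ that equals $1$
on $(-\infty,1/4]$ and $0$ on $[3/4,\infty)$, and put
$\chi := \sigma(\psi/\Delta)$. Properties (a) and (b) follow from
\eqref{eq:softmin}. The chain rule gives $|\nabla_i\chi| \ls 1/\Delta$ and
$|\nabla_i\nabla_j\chi| \ls 1/\Delta^2 + \theta/\Delta$, which is (c).
\end{proof}

\subsection{From zero sets to separators}

\begin{proof}[Proof of Theorem~\ref{thm:single}]
If $d_I$ vanishes on $P$, take $u = 0$. Otherwise, identify the points of $P$ at
$d_I$-distance zero. The result is isometric to a subset of $\ell_1$. Apply
Theorem~\ref{thm:cnr} to it, with $\nu$ the image of the counting measure on $P$,
and let $Z \subseteq P$ be the preimage of the resulting zero set.

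For $y \in P$ and integers $j \geq 0$ with $4^j \leq \log n$, define
\begin{gather*}
  \lambda(y) := \log\frac{V_{P,I}(y,K\tau)}{V_{P,I}(y,\tau/K)} \in [0,\log n]\,,
  \qquad \Delta_j := \frac{\tau}{2^{j+2}K}\,, \\
  Y_j := \left\{ y \in P : 4^j \leq \lambda(y) < 4^{j+1} \text{ and }
  d_I(y,Z) \geq \Delta_j \right\}.
\end{gather*}
Let $\chi_j := \chi_{Y_j,I,\Delta_j}$ and $u := \tau\sum_j \chi_j$. Property
\ref{S:coord} is immediate. Property \ref{S:smooth} holds because
\[
  H(u) \ls \tau \sum_j \frac{\log n}{\Delta_j^2}
  \ls \frac{\log n}{\tau}\sum_j 4^j \ls \frac{(\log n)^2}{\tau}\,.
\]

To prove \ref{S:slope}, suppose that $\chi_j$ or its gradient is nonzero at
$z \in Q$. Then some $y \in Y_j$ has $d_I(z,y) < \Delta_j \leq \tau/(4K)$. By the
triangle inequality,
\[
  V_{P,I}(z,\tau/(2K)) \leq V_{P,I}(y,\tau/K)
  \qquad\text{and}\qquad
  V_{P,I}(z,2K\tau) \geq V_{P,I}(y,K\tau)\,,
\]
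and so $\gamma(z) \geq \lambda(y) \geq 4^j$. Lemma~\ref{lem:cutoff}(c) now gives
\[
  \frac{u(z)}{\tau} + \|\nabla u(z)\|_\infty \ls \sum_{j \geq 0 \,:\, 4^j \leq \gamma(z)} 2^j\,.
\]
The sum is empty if $\gamma(z) < 1$. Otherwise it is at most
$2\sqrt{\gamma(z)} \leq 2\gamma(z)$.

To prove \ref{S:sep}, name the two points so that
$V_{P,I}(y,\tau/K) \leq V_{P,I}(x,\tau/K)$. Since $K \geq 4$, the $d_I$-balls of
radius $\tau/K$ around $x$ and $y$ are disjoint, and both lie in the ball of radius
$K\tau$ around $y$. Hence $\lambda(y) \geq 1$, and there is an index $j$ with
$4^j \leq \lambda(y) < 4^{j+1}$. By the choice of $K$, the ratio of measures in
Theorem~\ref{thm:cnr} is at most $2^{\lambda(y)}$. So with probability at least
$p_0$, we have $x \in Z$ and
\[
  d_I(y,Z) \geq \frac{\tau}{K\sqrt{1+\lambda(y)}} \geq \Delta_j\,.
\]
On this event $y \in Y_j$, so $u(y) \geq \tau$. Moreover, $x \in Z$ implies that
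$d_I(x,Y_{j'}) \geq \Delta_{j'}$ for every $j'$, so $u(x) = 0$.
\end{proof}

\section{Combining the scales}\label{sec:multi}

Let $C_0$ and $C_1$ be sufficiently large universal constants. Let $R$ be the
smallest power of two that is at least $C_0(\log n)^2$, and let
$M := C_1\sqrt{\log n}$. The implicit constants in this section do not depend on
$C_0$ or $C_1$. We will construct a random infinitely differentiable function
$F : \R^N \to \R$ with the following two properties.

\begin{lemma}[Gradient control]\label{lem:lip}
For every outcome and every $z \in Q$,
\[
  \|\nabla F(z)\|_\infty \leq M + O\bigl(\sqrt{\log n\log R}\bigr)\,.
\]
\end{lemma}

\begin{lemma}[Separation]\label{lem:sep}
For all distinct $x,y \in X$,
\[
  \Pr\left(|F(x)-F(y)| \geq \frac{d(x,y)}{8}\right) \geq \frac{p_0}{56}\,.
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Once $C_0$ and $C_1$ are fixed, the bound in Lemma~\ref{lem:lip} is at most
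$L := C_2\sqrt{\log n\log\log n}$ for a universal constant $C_2$. By
\eqref{eq:first}, the restriction of $F/L$ to $X$ is $1$-Lipschitz.
Lemma~\ref{lem:sep} then gives the theorem with $C = 8C_2$ and $c = p_0/56$.
\end{proof}

\subsection{The construction}

Let $T_*$ be an integer power of $R$ with $T_* \geq R^3\diam(X)$. Let $J \geq 1$
be an integer such that $R^{6-7J}T_*$ is at most the smallest nonzero distance in
$X$. Choose a shift $s \in \{0,1,\ldots,6\}$ uniformly at random, and define, for
$b \geq 0$,
\[
  T_b := R^{s-7b}\,T_*\,, \qquad
  \cT_b := \left\{ 2^j : j \in \mathbb Z,\ T_b/R^5 \leq 2^j \leq T_b/R^3 \right\}.
\]
Thus $|\cT_b| = 2\log R+1$. Starting from $F_0 := 0$, perform the following
\emph{stage} for $b = 0,1,\ldots,J-1$. Every sample uses fresh randomness.

\begin{enumerate}
  \item \emph{Partition.} Sample a partition $\cP_b$ of $X$ from
  Lemma~\ref{lem:padded} with $T = T_b$. For each cluster $P \in \cP_b$, define its
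  core and its cutoff function by
  \[
    P^\circ := \{x \in P : X \cap B(x,T_b/R) \subseteq P\}\,, \qquad
    \chi_P := \chi_{P^\circ,\,[N],\,T_b/(2R)}\,.
  \]
  \item \emph{Freeze.} For each $P \in \cP_b$, pick a point $a_P \in P$ and define
  the set of active coordinates
  \[
    I_P := \{ i \in [N] : |\nabla_i F_b(a_P)| \leq M+1 \}\,.
  \]
  \item \emph{Separate.} For each $P \in \cP_b$ and $\tau \in \cT_b$, sample
  $u_{P,\tau}$ from Theorem~\ref{thm:single}, applied to $P$, $I_P$, and $\tau$.
  \item \emph{Add.} Sample independent uniform signs $\eps_{P,\tau} \in \{-1,1\}$,
  and put
  \[
    h_b := \sum_{P \in \cP_b} \sum_{\tau \in \cT_b} \eps_{P,\tau}\, \chi_P\, u_{P,\tau}\,,
    \qquad F_{b+1} := F_b + h_b\,.
  \]
\end{enumerate}
The final function is $F := F_J$. The objects indexed by a cluster $P$ also depend
on the stage, which will be clear from context.

\subsection{Estimates for a single stage}

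For $P \in \cP_b$, define $U_P := \{z \in Q : d(z,P^\circ) < T_b/(2R)\}$ and
abbreviate $\gamma_{P,\tau} := \gamma_{P,I_P,\tau}$. The function $\chi_P$ and all
its derivatives vanish on $Q \setminus U_P$. The cores of distinct clusters are at
distance greater than $T_b/R$, so the sets $\{U_P : P \in \cP_b\}$ are pairwise
disjoint. Thus at any point of $Q$, at most one cluster contributes to $h_b$ and
its derivatives. The triangle inequality also gives
\begin{equation}\label{eq:sandwich}
  X \cap B(z,T_b/(2R)) \subseteq P \subseteq B(z,2T_b)\,, \qquad \forall z \in U_P\,.
\end{equation}

The numbers $\gamma_{P,\tau}(z)$ refer to a pseudometric that changes from stage
to stage. We bound them by growth ratios in the original metric, which telescope.
Write $V := V_{X,[N]}$ and
\begin{equation}\label{eq:telescope}
  \Gamma_b(z) := \log\frac{V(z,2T_b)}{V(z,2T_{b+1})} \geq 0\,,
  \qquad\text{so that}\qquad
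  \sum_{b=0}^{J-1}\Gamma_b(z) \leq \log n\,.
\end{equation}
The only randomness in $\Gamma_b(z)$ is the shift $s$.

\begin{lemma}\label{lem:growth}
If $P \in \cP_b$ and $z \in U_P$, then
$\sum_{\tau \in \cT_b}\gamma_{P,\tau}(z) \ls \Gamma_b(z)$.
\end{lemma}

\begin{proof}
Each $\gamma_{P,\tau}(z)$ is a sum of $\log(4K^2)$ consecutive increments of the
nondecreasing sequence $j \mapsto \log V_{P,I_P}(z,2^j)$. Each increment occurs
for at most $\log(4K^2)$ values of $\tau$. The smallest radius involved is
$r := T_b/(2KR^5)$, and therefore
\[
  \sum_{\tau \in \cT_b}\gamma_{P,\tau}(z) \leq \log(4K^2)\cdot\log\frac{|P|}{V_{P,I_P}(z,r)}\,.
\]
By \eqref{eq:sandwich}, $|P| \leq V(z,2T_b)$. We may assume that $R^2 \geq 4K$, so
that $2T_{b+1} \leq r \leq T_b/(2R)$. Using \eqref{eq:sandwich} again, together
with $d_{I_P} \leq d$, we get $V_{P,I_P}(z,r) \geq V(z,r) \geq V(z,2T_{b+1})$.
\end{proof}

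The next lemma is the reason for the gaps between stages. Seen from stage $b$, the
earlier stages are almost affine and the later ones are negligible.

\begin{lemma}\label{lem:gap}
The following hold for every stage $b$.
\begin{enumerate}[label=\textup{(\alph*)}]
  \item If $P \in \cP_b$ and $z \in U_P$, then
        $\|\nabla F_b(z)-\nabla F_b(a_P)\|_\infty \leq 1$.
  \item If $z \in Q$, then $|F(z)-F_{b+1}(z)| \leq T_b/(4R^5)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Delta := T_b/(2R)$, and note that $\Delta \geq \tau$ for all
$\tau \in \cT_b$. The product rule, \ref{S:slope}, \ref{S:smooth}, and
Lemma~\ref{lem:cutoff}(c) give
\[
  H(\chi_P\, u_{P,\tau}) \ls \frac{(\log n)^2}{\tau} + \frac{\sqrt{\log n}}{\Delta}
  + \tau\sqrt{\log n}\cdot\frac{\log n}{\Delta^2} \ls \frac{(\log n)^2}{\tau}\,.
\]
Sum over $\tau \in \cT_b$, recalling that at most one cluster contributes at each
point. This gives $H(h_b) \ls (\log n)^2R^5/T_b$, so $H(h_b) \leq R^6/T_b$ when
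$C_0$ is large enough. Consequently,
\[
  H(F_b) \leq \sum_{b' < b}\frac{R^6}{T_{b'}} \leq \frac{2}{R\,T_b}\,.
\]
By \eqref{eq:sandwich} we have $d(z,a_P) \leq 2T_b$. So \eqref{eq:second} bounds
the quantity in (a) by $4/R \leq 1$.

For (b), property \ref{S:slope} gives $|h_b| \ls \sqrt{\log n}\; T_b/R^3$ on $Q$,
so $|h_b| \leq T_b$ when $C_0$ is large enough. Hence
$|F-F_{b+1}| \leq \sum_{b'>b}T_{b'} \leq 2T_b/R^7 \leq T_b/(4R^5)$ on $Q$.
\end{proof}

\subsection{Gradient control}

\begin{proof}[Proof of Lemma~\ref{lem:lip}]
Fix an outcome, a point $z \in Q$, and a coordinate $i$, and write
$g_b := \nabla_iF_b(z)$. If $z \in U_P$ for some $P \in \cP_b$, then
$g_{b+1}-g_b = \alpha_b+\delta_b$, where
\[
  \alpha_b := \chi_P(z)\sum_{\tau \in \cT_b}\eps_{P,\tau}\nabla_iu_{P,\tau}(z)\,,
  \qquad
  \delta_b := \nabla_i\chi_P(z)\sum_{\tau \in \cT_b}\eps_{P,\tau}\,u_{P,\tau}(z)\,.
\]
If there is no such cluster, then $g_{b+1} = g_b$, and we put
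$\alpha_b = \delta_b = 0$.

The terms $\delta_b$ are present even when coordinate $i$ is frozen, but they are
summable. Indeed, Lemma~\ref{lem:cutoff}(c), \ref{S:slope}, and
Lemma~\ref{lem:growth} give
\[
  |\delta_b| \ls \frac{R}{T_b}\sum_{\tau \in \cT_b}\tau\,\gamma_{P,\tau}(z)
  \ls \frac{\Gamma_b(z)}{R^2}\,.
\]
By \eqref{eq:telescope}, $\sum_b|\delta_b| \leq 1$ when $C_0$ is large enough.

For the terms $\alpha_b$, we use \ref{S:slope}, the Cauchy--Schwarz inequality,
and Lemma~\ref{lem:growth}:
\begin{equation}\label{eq:overshoot}
  |\alpha_b| \ls \sum_{\tau \in \cT_b}\sqrt{\gamma_{P,\tau}(z)}
  \ls \sqrt{|\cT_b|\,\Gamma_b(z)} \ls \sqrt{\log R\,\log n}\,.
\end{equation}
Moreover, $\alpha_b = 0$ whenever $|g_b| > M+2$. In that case
Lemma~\ref{lem:gap}(a) gives $|\nabla_iF_b(a_P)| > M+1$, so $i \notin I_P$ and
\ref{S:coord} applies.

Let $b \in \{0,\ldots,J\}$ be the largest index with $|g_b| \leq M+2$. It exists
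because $g_0 = 0$. If $b = J$, we are done. Otherwise $\alpha_{b'} = 0$ for all
$b < b' < J$, and so
\[
  |g_J| \leq |g_b| + |\alpha_b| + \sum_{b' = b}^{J-1}|\delta_{b'}|
  \leq M + 3 + O\bigl(\sqrt{\log n\log R}\bigr)\,. \qedhere
\]
\end{proof}

\subsection{Separation analysis}

We first show that a given partial derivative is unlikely to reach the barrier.

\begin{lemma}\label{lem:variance}
For every $z \in Q$, $i \in [N]$, and $0 \leq b \leq J$, and for every value of
the shift,
\[
  \Pr\bigl(|\nabla_iF_b(z)| > M \mid s\bigr) \leq \tfrac14\,.
\]
\end{lemma}

\begin{proof}
Consider a stage $b'$, and condition on everything that is sampled before its
signs. Then $\nabla_ih_{b'}(z)$ has mean zero. It vanishes unless $z \in U_P$ for
some $P \in \cP_{b'}$. In that case, by Lemma~\ref{lem:cutoff}(c), \ref{S:slope},
and Lemma~\ref{lem:growth}, its second moment is
\[
  \sum_{\tau \in \cT_{b'}}\bigl(\nabla_i(\chi_P\,u_{P,\tau})(z)\bigr)^2
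  \ls \sum_{\tau \in \cT_{b'}}\left(1+\frac{R\tau}{T_{b'}}\right)^2\gamma_{P,\tau}(z)
  \ls \Gamma_{b'}(z)\,.
\]
Thus, given $s$, the sequence $(\nabla_iF_b(z))_{b}$ is a martingale starting at
zero. Its increments are orthogonal, so \eqref{eq:telescope} gives
$\E[(\nabla_iF_b(z))^2 \mid s] \ls \log n$. The claim follows from Chebyshev's
inequality when $C_1$ is large enough.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sep}]
Let $T$ be the unique integer power of $R$ such that
\begin{equation}\label{eq:window}
  T/R^4 < d(x,y) \leq T/R^3\,.
\end{equation}
Then $T < R^4\diam(X) \leq RT_*$, so $T \leq T_*$. Hence there is a value of the
shift $s$ for which $T = T_b$ with some $b \geq 0$. Since $T > d(x,y)$, the choice
of $J$ ensures that $b < J$. This value of $s$ has probability $1/7$, and we
condition on it. We now condition on four more events, in the order in which they
are determined.

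\medskip\noindent
\emph{Most of the distance survives.}
Let $W := \{i \in [N] : |\nabla_iF_b(x)| > M\}$. By Lemma~\ref{lem:variance},
\[
  \E\,d_W(x,y) = \sum_{i=1}^N\mu_i|x_i-y_i|\;\Pr(i \in W) \leq \frac{d(x,y)}{4}\,.
\]
So $d_W(x,y) \leq d(x,y)/2$ with probability at least $1/2$. This event is
determined before stage $b$.

\medskip\noindent
\emph{The pair is padded.}
We may assume that $R \geq A\log n$. Then, with probability at least $1/2$, the
point $x$ lies in the core of its cluster $P \in \cP_b$. In that case
\eqref{eq:window} gives $y \in P$ and $d(y,P^\circ) \leq T_b/(8R)$. Therefore
$x,y \in U_P$ and $\chi_P(x) = \chi_P(y) = 1$.

By Lemma~\ref{lem:gap}(a), every coordinate outside $I_P$ belongs to $W$. Hence
$d(x,y)/2 \leq d_{I_P}(x,y) \leq d(x,y)$. Let $\tau$ be the power of two with
$\tau \leq d_{I_P}(x,y) < 2\tau$. Then $d(x,y)/4 < \tau \leq d(x,y)$, and
\eqref{eq:window} shows that $\tau \in \cT_b$. Note that $P$, $I_P$, and $\tau$
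are all determined before the separators of stage $b$ are sampled.

\medskip\noindent
\emph{The separator succeeds.}
By \ref{S:sep}, we have $|u_{P,\tau}(x)-u_{P,\tau}(y)| \geq \tau$ with probability
at least $p_0$.

\medskip\noindent
\emph{The sign is favorable.}
Fix all the remaining randomness of stage $b$ except $\eps_{P,\tau}$. Then
\[
  F_{b+1}(x)-F_{b+1}(y) = t + \eps_{P,\tau}\bigl(u_{P,\tau}(x)-u_{P,\tau}(y)\bigr)
\]
for a fixed number $t$. For at least one of the two signs, this has absolute value
at least $\tau$.

\medskip
All of these events occur together with probability at least
$\frac17\cdot\frac12\cdot\frac12\cdot p_0\cdot\frac12 = p_0/56$. When they do,
Lemma~\ref{lem:gap}(b) shows that whatever happens in the later stages,
\[
  |F(x)-F(y)| \geq \tau - \frac{T_b}{2R^5} \geq \frac\tau2 \geq \frac{d(x,y)}{8}\,. \qedhere
\]
\end{proof}

\section{Applications}\label{sec:app}

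\subsection{Embeddings in logarithmic dimension}

\begin{proof}[Proof of Theorem~\ref{thm:dim}]
Let $C$ and $c$ be as in Theorem~\ref{thm:main}, and put
$D := C\sqrt{\log n\log\log n}$ and $k := \lceil 16(\ln n)/c\rceil$. Let
$\Phi := (f_1,\ldots,f_k)$ consist of independent copies of the function from that
theorem. For distinct $x,y \in X$, define
\[
  S_{xy} := \{ j \in [k] : |f_j(x)-f_j(y)| \geq \|x-y\|_1/D \}\,.
\]
A Chernoff bound gives $\Pr(|S_{xy}| < ck/2) \leq e^{-ck/8} \leq n^{-2}$. We may
therefore fix an outcome in which $|S_{xy}| \geq ck/2$ for every pair.

A symmetric norm is monotone in the absolute values of the coordinates. Since each
$f_j$ is $1$-Lipschitz, this gives $\|\Phi(x)-\Phi(y)\| \leq \|x-y\|_1$. The set
$[k]$ can be covered by $\lceil 2/c\rceil$ sets of size $|S_{xy}|$, so the
indicator vector of $S_{xy}$ has norm at least $1/\lceil 2/c\rceil$. By
monotonicity again, $\|\Phi(x)-\Phi(y)\| \geq \|x-y\|_1/(\lceil 2/c\rceil D)$.
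\end{proof}

\subsection{Vertex and polymatroid capacities}

Say that a pseudometric on the vertices of $G$ is \emph{supported on $G$} if it is
the shortest-path distance for some nonnegative edge lengths. Its distortions are
computed after identifying points at distance zero. We use the following two
facts, both of which are recorded in \cite[\S 1.2]{LMM12}.

\begin{theorem}[\cite{LLR95,GNRS04}]\label{thm:edge}
Every pseudometric $\rho$ supported on $G$ satisfies
$c_1(S,\rho) \leq \gape(G,S)$.
\end{theorem}

\begin{theorem}[\cite{CKRV12}, extending \cite{FHL08}]\label{thm:poly}
If $\cdom(S,\rho) \leq D$ for every pseudometric $\rho$ supported on $G$, then
$\gapp(G,S) \leq 2D$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:flow}]
Let $\rho$ be supported on $G$. The space $(S,\rho)$ has at most $n$ points, and
Theorem~\ref{thm:main} applies to smaller sets by adding points. So
Corollary~\ref{cor:compare} and Theorem~\ref{thm:edge} give
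\[
  \cdom(S,\rho) \ls c_1(S,\rho)\sqrt{\log n\log\log n}
  \leq \gape(G,S)\sqrt{\log n\log\log n}\,.
\]
The claim now follows from Theorem~\ref{thm:poly}.
\end{proof}

\end{document}
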